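\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[shortlabels]{enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bX}{\mathbb{X}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\oO}{\overline{\Omega}}
\newcommand{\rs}{\bar\rho}
\newcommand{\avg}{\mathrm{avg}}
\newcommand{\osc}{\mathrm{osc}}
\newcommand{\eps}{\varepsilon}
\newcommand{\rd}{\,\mathrm{d}}
\DeclareMathOperator{\mdiv}{div}

\begin{document}

\title{Stability of stratified porous medium flow in bounded domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

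\begin{abstract}
We determine all smooth bounded domains in two and three dimensions in which a fluid at rest, with density decreasing in height, is a stable solution of the incompressible porous medium equation or of the damped inviscid Boussinesq system.
They are the domains on whose boundary the height has exactly two critical points, both nondegenerate.
There, every small smooth perturbation yields a global solution, and its density converges to the decreasing rearrangement of the initial density faster than any power of time.
The proof combines a splitting of the density into an average and a mean value zero part with a commutator calculus for orthogonal polynomials on the ball.
\end{abstract}

\maketitle

\section{Introduction}

The incompressible porous medium (IPM) equation describes a fluid of variable density which moves under gravity according to Darcy's law.
If inertia is retained, one obtains the inviscid Boussinesq system with velocity damping.
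In both models the density is transported without diffusion, and every density depending only on the height is at rest.
One expects such a state to be stable when the heavier fluid lies below the lighter one.

Elgindi \cite{E} confirmed this for the IPM equation on $\R^2$ and $\mathbb{T}^2$.
Castro, C\'ordoba and Lear \cite{CCL1,CCL2} treated both models in a flat periodic strip, for perturbations whose vertical derivatives of even order vanish on the walls; see also Jang and Kim \cite{JK}.
Park \cite{P} used the potential energy to handle general profiles in the strip, for perturbations vanishing on the walls.
In the plane, the regularity assumptions were lowered by Bianchini, Crin-Barat and Paicu \cite{BCP} and by Bianchini, Jo, Park and Wang \cite{BJPW}.
Kiselev and Yao \cite{KY} showed that perturbations which are small only in low norms can create small scales.
For viscous analogues we refer to Doering, Wu, Zhao and Zheng \cite{DWZZ} and to Dalibard, Guillod and Leblond \cite{DGL}.

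The stability theorems in \cite{E,CCL1,CCL2,JK,P,BCP,BJPW} concern domains which are invariant under horizontal translations.
In a bounded container this symmetry is lost.
The level sets of the density meet the wall, and at some points they must be tangent to it.
To our knowledge, nonlinear stability has remained open for every smooth bounded domain, including the disk.

We answer the question for all smooth bounded domains in $\R^2$ and $\R^3$.
Stability holds if and only if the boundary has exactly two horizontal tangencies and both are nondegenerate.
In the stable case the density perturbation is subject to no condition on the boundary, and the solution converges in $C^\infty$ to an explicit limit.

Our splitting of the density resembles the method by which Binz, Brandt, Hieber and Roy \cite{BBHR}, following Haak, Maity, Takahashi and Tucsnak \cite{HMTT}, dealt with a continuum of equilibria for a rigid body in a liquid crystal.
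After a transformation to a reference domain, they split the unknown into its average and a part with mean value zero.
Only the second part is damped, and the first stays bounded because its forcing is integrable in time.
Here the averages are taken over horizontal slices, as in the periodic settings above, so they form an infinite dimensional space.
We take from \cite{DGL,P} the identification of the limit as a rearrangement, and from \cite{P} the derivation of decay from the potential energy by interpolation.
As in the work of Guo and Tice \cite{GT}, the highest norm in each estimate is allowed to grow.

The main difficulty is that the damping has no spectral gap.
Decay therefore has to be paid for with derivatives, and these must be bounded uniformly in time up to the points of tangency.
We map the container onto the unit ball, preserving the height, and measure regularity by the degree in an expansion into orthogonal polynomials.
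The Helmholtz projection of a ball preserves this degree.
This fact is classical in the theory of rotating fluids, see Backus and Rieutord \cite{BR} and Colin de Verdi\`ere and Vidal \cite{CV}, and the corresponding scale of spaces belongs to the degenerate elliptic theory of Baouendi and Goulaouic \cite{BG}.
What we add is the use of the degree as a commutator.
It passes through variable coefficients and transport terms as a derivative does on the torus, and it controls all derivatives up to the boundary.

Section~\ref{sec:main} contains the model and the results.
Section~\ref{sec:energy} treats the energy and the limit profile, and Section~\ref{sec:change} the passage to the ball.
In Section~\ref{sec:linear} we develop the polynomial calculus and bound the linearized evolution.
Local solutions are constructed in Section~\ref{sec:local}.
Stability is proved in Section~\ref{sec:global}, and instability in Section~\ref{sec:inst}.

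\section{The model and the main results}\label{sec:main}

Let $d\in\{2,3\}$, and let $\Omega\subset\R^d$ be a bounded connected open set with $C^\infty$ boundary and outer normal $\nu$.
We write $x=(x',x_d)$ and $\nabla=(\nabla',\partial_d)$.
For a fixed $\tau\ge0$ we consider
\begin{equation}\label{eq:model}
\left\{
\begin{aligned}
\partial_t\rho+u\cdot\nabla\rho&=0,\qquad \mdiv u=0 &&\text{in }\Omega,\\
\tau(\partial_tu+u\cdot\nabla u)+u+\nabla\pi&=-\rho e_d &&\text{in }\Omega,\\
u\cdot\nu&=0 &&\text{on }\partial\Omega,\\
\rho(0)=\rho_0,\qquad \tau u(0)&=\tau u_0.
\end{aligned}
\right.
\end{equation}
This is the IPM equation if $\tau=0$ and the damped Boussinesq system if $\tau>0$.
By \emph{data} we mean $\rho_0\in C^\infty(\oO)$ and $u_0\in C^\infty(\oO)^d$ with $\mdiv u_0=0$ and $u_0\cdot\nu=0$; for $\tau=0$ we put $u_0=0$.
Solutions are smooth up to the boundary, and the pressure is taken modulo functions of time.

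After a translation and a dilation of $x$, $u$ and $\rho$ by a common factor, the range of $x_d$ on $\oO$ is $[-1,1]$.
We fix a profile $\rs\in C^\infty([-1,1])$ with $\rs'<0$, extend it to a diffeomorphism of $\R$, and identify functions of $x_d$ with functions on $\oO$.
Then $(\rs,0)$ is a stationary solution.
For $f\in C(\oO)$, let $f^*$ be the nonincreasing function of $x_d$ which has the same distribution function on $\Omega$ as $f$.

A \emph{critical point} means, unless another function is named, a critical point of $x_d|_{\partial\Omega}$.
It is nondegenerate if and only if the (Gaussian) curvature of $\partial\Omega$ does not vanish there.
Our condition on the container is
\begin{equation}\label{H}\tag{H}
\text{there are exactly two critical points, and both are nondegenerate.}
\end{equation}

\begin{thm}\label{thm:stable}
Assume \eqref{H}.
There are $k\in\mathbb{N}$ and $\delta>0$ such that for all data with
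\[
\|\rho_0-\rs\|_{C^k}+\|u_0\|_{C^k}<\delta,
\]
problem \eqref{eq:model} has a unique solution on $[0,\infty)$.
The profile $\rho_0^*$ belongs to $C^\infty([-1,1])$ and has negative derivative, and for every $n\in\mathbb{N}$
\begin{equation}\label{eq:decay}
K_n:=\sup_{t\ge0}\,(1+t)^n\bigl(\|\rho(t)-\rho_0^*\|_{C^n}+\|u(t)\|_{C^n}\bigr)<\infty .
\end{equation}
Moreover, $K_n+\|\rho_0^*-\rs\|_{C^n}\to0$ as $(\rho_0,u_0)\to(\rs,0)$ in $C^\infty$.
\end{thm}

\begin{rem}
\begin{enumerate}[(a)]
\item Condition \eqref{H} holds for every convex domain with positive curvature at its top and bottom. It also holds for many nonconvex domains, such as an hourglass with round ends.
\item The theorem has no analogue in the periodic strip without a boundary condition. Each wall of the strip is invariant under the flow, so uniform convergence to a function of $x_d$ forces $\rho_0$ to be constant on it.
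\item We do not attempt to find the smallest admissible $k$.
\end{enumerate}
\end{rem}

The second result shows that \eqref{H} is necessary.

\begin{thm}\label{thm:unstable}
Assume that \eqref{H} fails.
Then there is $\eps_0>0$ such that every $C^\infty$-neighbourhood of $\rs$ contains some $\rho_0$ for which \eqref{eq:model} with $u_0=0$ has no solution on $[0,\infty)$ satisfying
\begin{equation}\label{eq:close}
\sup_{t\ge0}\|\rho(t)-\rs\|_{C^2}\le\eps_0 .
\end{equation}
\end{thm}

Call $(\rs,0)$ \emph{stable} if for every $\eps_0>0$ all data in some $C^\infty$-neighbourhood of $(\rs,0)$ have global solutions satisfying \eqref{eq:close}.
The two theorems combine to the following statement.

\begin{cor}
The state $(\rs,0)$ is stable if and only if $\Omega$ satisfies \eqref{H}.
\end{cor}

We shall use Ehresmann's theorem in the following form.
Let a proper smooth function map a manifold with boundary onto an open interval.
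If neither the function nor its restriction to the boundary has a critical point, then it is a trivial smooth fibration.

\section{Energy, equilibria and the limit profile}\label{sec:energy}

\subsection{Energy and equilibria}
The flow $X_t$ of $u$ consists of volume preserving diffeomorphisms of $\oO$, and $\rho(t)\circ X_t=\rho_0$.
In particular, $\rho(t)$ and $\rho_0$ are equimeasurable.

\begin{lem}\label{lem:energy}
Every solution satisfies
\begin{equation}\label{eq:energy}
\frac{\mathrm d}{\mathrm dt}\int_\Omega\Bigl(x_d\,\rho+\frac\tau2|u|^2\Bigr)\rd x=-\int_\Omega|u|^2\rd x .
\end{equation}
If the solution is global and $\rho$ is bounded in $C^2$, then there are $t_n\to\infty$ such that $\rho(t_n)$ converges in $C^1(\oO)$ to a function $\rho_\infty$ which is equimeasurable with $\rho_0$ and satisfies $\nabla'\rho_\infty=0$.
\end{lem}

\begin{proof}
Multiply the transport equation by $x_d$ and the momentum equation by $u$, and integrate. This gives \eqref{eq:energy}.
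Since the energy is bounded below, a global solution has $u\in L^2((0,\infty)\times\Omega)$.
Choose $t_n$ by the Arzel\`a--Ascoli theorem.
As $|\partial_t\rho|\le C|u|$, we have $\rho(t_n+t)\to\rho_\infty$ in $L^2$, uniformly for $t\in[0,1]$.
Test the momentum equation with $\chi(t-t_n)(\partial_d\psi\,e_i-\partial_i\psi\,e_d)$, where $i<d$, $\psi\in C_c^\infty(\Omega)$, and $\chi\in C_c^\infty(0,1)$ has integral one.
The terms containing $u$ tend to zero, and we obtain $\int_\Omega\rho_\infty\partial_i\psi\rd x=0$.
\end{proof}

\subsection{The limit profile}
The rearrangement of a smooth function is in general not smooth.
Condition \eqref{H} rules this out near $\rs$.

\begin{prop}\label{prop:rearr}
Assume \eqref{H}.
For $\rho_0$ in a $C^\infty$-neighbourhood of $\rs$, the profile $\rho_0^*$ is smooth on $[-1,1]$ with negative derivative, and $\rho_0^*\to\rs$ in $C^\infty$ as $\rho_0\to\rs$ in $C^\infty$.
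\end{prop}

\begin{proof}
Put $h=\rs^{-1}\circ\rho_0$, and extend $h-x_d$ to $\R^d$ by a continuous linear extension operator, with fixed compact support.
For $h$ near $x_d$, the map $x\mapsto(x',h(x))$ is a diffeomorphism of $\R^d$.
Also, $h|_{\partial\Omega}$ has exactly two critical points. They are nondegenerate, and their values $c_-<c_+$ are the extrema of $h$ on $\oO$.
Let
\[
V_h(c)=|\{x\in\Omega:h(x)<c\}| .
\]
Continuity below always refers to the $C^\infty$ topologies.

Away from the two critical points, $\oO$ is covered by charts in which $h$ is one coordinate and, at the boundary, a defining function of $\Omega$ is another.
These charts depend continuously on $h$.
A partition of unity shows that $V_h$ is smooth on $(c_-,c_+)$ with $V_h'>0$, and that it depends continuously on $h$ on compact subsets of $(-1,1)$.

Near the bottom, in the coordinates $(x',h)$, the domain is $\{h>\varphi(x')\}$, where $\varphi$ has a nondegenerate minimum $c_-$ at a point $a$.
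Set
\[
\xi=\Bigl(\int_0^1(1-t)\nabla^2\varphi\bigl(a+t(x'-a)\bigr)\rd t\Bigr)^{1/2}(x'-a),\qquad \eta=h-c_- .
\]
In the coordinates $(\xi,\eta)$ the domain is $\{\eta>|\xi|^2\}$.
Lebesgue measure has a smooth positive density $j_h$, which is defined on a fixed neighbourhood of the origin and depends continuously on $h$.
Thus, for $r$ in a fixed interval $[0,r_0]$,
\[
V_h(c_-+r)=r^{\frac{d+1}2}A_h(r),\qquad A_h(t^2)=\int_{|\xi|^2<\eta<1}j_h(t\xi,t^2\eta)\rd\xi\rd\eta .
\]
The last integral is a smooth even function of $t$.
By Whitney's theorem \cite{W}, such a function is a smooth function of $t^2$, and this correspondence is continuous by the closed graph theorem.
Hence $A_h$ is smooth, positive and continuous in $h$.
It follows that $V_h^{2/(d+1)}$ is smooth up to $c_-$, with positive derivative.
In the same way, $(|\Omega|-V_h)^{2/(d+1)}$ is smooth up to $c_+$, with negative derivative.

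Consequently $\kappa_h=V_h^{-1}\circ V_{x_d}$ is a diffeomorphism from $[-1,1]$ onto $[c_-,c_+]$ which depends continuously on $h$.
It remains to note that $\rho_0^*=\rs\circ\kappa_h$ and $\kappa_{x_d}=\mathrm{id}$.
\end{proof}

Until the end of Section~\ref{sec:global} we assume \eqref{H}, take $\rho_0$ as in Proposition~\ref{prop:rearr}, and put
\[
\sigma=-(\rho_0^*)'>0 .
\]
The constants in $\lesssim$ and $\simeq$ may depend on $\Omega$, $\tau$ and the regularity index at hand.
They depend on the data only through a positive lower bound for $\sigma$ and an upper bound for some $C^l$-norm of $\sigma$.
By Proposition~\ref{prop:rearr}, each of them is uniform on some $C^\infty$-neighbourhood of $\rs$.

Define $\Psi$ on the range of $\rho_0^*$ by $\Psi'(\rho_0^*(z))=-z$, so that $\Psi''(\rho_0^*)=1/\sigma$.
By equimeasurability and Taylor's formula,
\begin{equation}\label{eq:potential}
\int_\Omega x_d(\rho-\rho_0^*)\rd x=\int_\Omega\bigl(\Psi(\rho)-\Psi(\rho_0^*)-\Psi'(\rho_0^*)(\rho-\rho_0^*)\bigr)\rd x\simeq\|\rho-\rho_0^*\|_{L^2}^2 .
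\end{equation}

\section{Change of variables}\label{sec:change}

Let $\B$ be the closed unit ball of $\R^d$.

\begin{lem}
There is an orientation preserving diffeomorphism $\Phi\colon\B\to\oO$ with $\Phi_d(y)=y_d$.
\end{lem}

\begin{proof}
Near its top and bottom, $\partial\Omega$ is the graph of a function $\varphi_\pm$ with a nondegenerate extremum $\pm1$.
The Morse lemma gives orientation preserving local diffeomorphisms $\psi_\pm$ of $\R^{d-1}$ with $\varphi_\pm(\psi_\pm(y'))=\pm\sqrt{1-|y'|^2}$ for small $y'$.
For $z$ near $\pm1$, the map $E_z^\pm(\xi)=\psi_\pm(\sqrt{1-z^2}\,\xi)$ sends the closed unit ball $D$ of $\R^{d-1}$ onto the slice $\{x':(x',z)\in\oO\}$.

By Ehresmann's theorem there is a smooth family $E_z$, $|z|<1$, of orientation preserving diffeomorphisms from $D$ onto the slices.
Any two orientation preserving diffeomorphisms of $D$ are smoothly isotopic. This is elementary for an interval and follows from \cite{S} for a disk.
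So there is a smooth family $\gamma_z$ of diffeomorphisms of $D$ with $\gamma_z=E_z^{-1}\circ E_z^\pm$ for $z$ near $\pm1$.
Put
\[
\Phi(y',z)=\bigl(E_z\circ\gamma_z(y'/\sqrt{1-z^2}),\,z\bigr).
\]
Near the poles this equals $(\psi_\pm(y'),z)$, so $\Phi$ is a diffeomorphism.
\end{proof}

We introduce
\[
F=\nabla\Phi,\qquad J=\det F,\qquad G=J^{-1}F^\top F,\qquad m=J/\sigma ,
\]
and the new unknowns
\[
\theta=(\rho-\rho_0^*)\circ\Phi,\qquad w=JF^{-1}(u\circ\Phi),\qquad v=w/J .
\]
The function $m$ is smooth and positive, and $G$ is smooth, symmetric and positive definite.
Let $\bP$ be the Helmholtz projection of $L^2(\B)^d$ onto the divergence free fields tangent to the sphere.
By the Piola identity, the conditions $\mdiv u=0$ and $u\cdot\nu=0$ become $w=\bP w$.
We multiply the momentum equation by $F^\top$.
Since $F^\top e_d=e_d$ and $\rho_0^*e_d$ is a gradient, \eqref{eq:model} is equivalent to
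\begin{equation}\label{eq:ball}
\left\{
\begin{aligned}
m(\partial_t\theta+v\cdot\nabla\theta)-w_d&=0,\qquad w=\bP w,\\
\bP\bigl[\tau G\bigl(\partial_tw+v\cdot\nabla w+\Gamma(w,w)\bigr)+Gw+\theta e_d\bigr]&=0,
\end{aligned}
\right.
\end{equation}
with the transformed data $\theta_0$, $w_0$.
Here $\Gamma(w,w)=F^{-1}\bigl((w\cdot\nabla)(F/J)\bigr)w$ is quadratic in $w$ with smooth coefficients.
It is essential that the coupling terms $w_d$ and $\theta e_d$ have constant coefficients.
On the ball, the stability theorem takes the following form.

\begin{thm}\label{thm:ball}
For all data in a $C^\infty$-neighbourhood of $(\rs,0)$, system \eqref{eq:ball} has a unique solution on $[0,\infty)$.
For every $n$ there is $l$ such that
\[
\|\theta(t)\|_{C^n}+\|w(t)\|_{C^n}\lesssim(1+t)^{-n}\bigl(\|\theta_0\|_{C^l}+\|w_0\|_{C^l}\bigr).
\]
\end{thm}

\section{Linear theory}\label{sec:linear}

\subsection{The polynomial scale}
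Let $(\cdot,\cdot)$ be the inner product of $L^2(\B)$.
Let $\cP_n$ be the space of polynomials of degree at most $n$, and $S_n$ the orthogonal projection onto it, with $S_{-1}=0$.
We put $\Pi_n=S_n-S_{n-1}$ and, for $s\ge0$,
\[
\Lambda^sf=\sum_{n\ge0}(n+1)^s\,\Pi_nf,\qquad\|f\|_s=\|\Lambda^sf\|_{L^2},\qquad X^s=\{f\in L^2(\B):\|f\|_s<\infty\}.
\]
These operators act componentwise on vector fields.
The spaces $X^s$ are compactly embedded in one another, and H\"older's inequality gives
\begin{equation}\label{eq:interp}
\|f\|_r\le\|f\|_0^{1-r/s}\|f\|_s^{r/s},\qquad0\le r\le s .
\end{equation}
The splitting is
\begin{equation}\label{eq:split}
f=f_\osc+f_\avg ,
\end{equation}
where $f_\avg(y_d)$ is the mean value of $f$ over the slice of $\B$ at height $y_d$.

\begin{lem}\label{lem:scale}
Let $f\in C^\infty(\B)$ and $k\in\mathbb{N}$.
\begin{enumerate}[(a)]
\item We have $\|f\|_{H^k}\lesssim\|f\|_{2k+1}$ and $\|f\|_{2k}\lesssim\|f\|_{H^{2k}}$, so that $\bigcap_sX^s=C^\infty(\B)$. Moreover,
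\begin{equation}\label{eq:C1}
\|f\|_{C^1}\le\sum_n(n+1)^2\|\Pi_nf\|_{C^1}\lesssim\|f\|_9 .
\end{equation}
\item If $a\in C^1(\B)^d$ is tangent to the sphere, then $\|a\cdot\nabla f\|_0\lesssim\|a\|_{C^1}\|f\|_1$.
\item The projections $\bP$ and $f\mapsto f_\avg$ commute with all $S_n$, hence with $\Lambda^s$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\omega=1-|y|^2$. For $\mu\in\{0,1\}$ set
\[
Z_\mu f=-\omega^{-\mu}\mdiv\bigl(\omega^\mu(I-y\otimes y)\nabla f\bigr)=-\Delta f+(y\cdot\nabla)^2f+(d+2\mu)\,y\cdot\nabla f .
\]
Since $(I-y\otimes y)y=0$ on the sphere, $Z_\mu$ is symmetric on $C^\infty(\B)$ for the measure $\omega^\mu\rd y$.
Moreover, $Z_\mu-n(n+d+2\mu)$ maps $\cP_n$ into $\cP_{n-1}$.
Hence $Z_0\Pi_n=n(n+d)\Pi_n$, which gives $\|f\|_{2k}\lesssim\|(1+Z_0)^kf\|_0\lesssim\|f\|_{H^{2k}}$.
It also follows that, for $g\in\cP_n$,
\begin{equation}\label{eq:bern}
\int\omega^{\mu+1}|\nabla g|^2\le\int\omega^\mu\bigl(|\nabla g|^2-(y\cdot\nabla g)^2\bigr)\le n(n+d+2\mu)\int\omega^\mu g^2 .
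\end{equation}
From $\int\mdiv(\omega g^2y)=0$ and $\mdiv(\omega y)=(d+2)\omega-2$ we get
\[
\int g^2\le(d+2)\int\omega g^2+\int\omega^2|\nabla g|^2\lesssim(n+1)^2\int\omega g^2 .
\]
Applying this to $\partial_ig$ and using \eqref{eq:bern} with $\mu=0$, we obtain the Markov inequality $\|\nabla g\|_0\lesssim(n+1)^2\|g\|_0$.
Thus $\|g\|_{H^k}\lesssim(n+1)^{2k}\|g\|_0$.
The rest of (a) follows from $H^3\subset C^1$ and the Cauchy--Schwarz inequality.

For (b), the radial component of $a$ is bounded by $C\omega\|a\|_{C^1}$.
Therefore $|a\cdot\nabla f|^2\lesssim\|a\|_{C^1}^2(|\nabla f|^2-(y\cdot\nabla f)^2)$, and the integral of the last factor is $(Z_0f,f)\lesssim\|f\|_1^2$.

For (c), both projections are orthogonal, so it suffices to show that they preserve polynomials of degree at most $n$.
Let $g\in\cP_n^d$, and choose $p_1\in\cP_{n+1}$ with $\Delta p_1=\mdiv g$.
On the sphere, $(g-\nabla p_1)\cdot y$ has mean value zero, so it equals $\sum_{j=1}^{n+1}Y_j$ with homogeneous harmonic polynomials $Y_j$ of degree $j$.
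Then $\bP g=g-\nabla(p_1+\sum_jY_j/j)\in\cP_n^d$.
Finally, the slice average of $(y')^\alpha y_d^{\,j}$ is $c_\alpha(1-y_d^2)^{|\alpha|/2}y_d^{\,j}$, where $c_\alpha=0$ if $|\alpha|$ is odd.
\end{proof}

\subsection{Products and commutators}

\begin{lem}\label{lem:comm}
Let $a$ and $f$ be smooth.
Let either $T(a,f)=af$ and $r=0$, or $T(a,f)=a\cdot\nabla f$ with $a=\bP a$ and $r=1$.
Then for $s\ge1$
\begin{align}
\|\Lambda^sT(a,f)-T(a,\Lambda^sf)\|_0&\lesssim\|a\|_9\|f\|_{s-1+r}+\|a\|_s\|f\|_9,\label{eq:comm}\\
\|T(a,f)\|_s&\lesssim\|a\|_9\|f\|_{s+r}+\|a\|_s\|f\|_9.\label{eq:prod}
\end{align}
\end{lem}

\begin{proof}
Write $a_k=\Pi_ka$ and $f_l=\Pi_lf$.
The commutator is the sum over $k,l,n\ge0$ of
\[
I_{kln}=\bigl((n+1)^s-(l+1)^s\bigr)\,\Pi_nT(a_k,f_l).
\]
If an operator $L$ and its adjoint both raise the degree of polynomials by at most $j$, then $\Pi_nL\Pi_i=0$ for $|n-i|>j$.
This applies to multiplication by a polynomial of degree $j$.
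It also applies to $a_j\cdot\nabla$, which is skew-symmetric because $a_j=\bP a_j$ by Lemma~\ref{lem:scale}(c).

Consider first $k\le l$.
The observation, applied to $T(a_k,\cdot)$, shows that only $|n-l|\le k$ contributes.
By Lemma~\ref{lem:scale}(b),
\[
\|I_{kln}\|_0\lesssim k\,(l+1)^{s-1+r}\|a_k\|_{C^1}\|f_l\|_0 .
\]
For fixed $k$ and fixed $n-l$, these terms are mutually orthogonal.
There are $2k+1$ values of $n-l$, so the total contribution is at most $C\sum_k(k+1)^2\|a_k\|_{C^1}\|f\|_{s-1+r}$.

Now let $k>l$.
The operator $T(\cdot,f_l)$ is multiplication by $f_l$ or by $\nabla f_l$, so only $|n-k|\le l$ contributes, and
\[
\|I_{kln}\|_0\lesssim(k+1)^s\|a_k\|_0\|f_l\|_{C^1}.
\]
For fixed $l$ and fixed $n-k$ the terms are orthogonal, and the total contribution is at most $C\sum_l(l+1)\|f_l\|_{C^1}\|a\|_s$.

Together with \eqref{eq:C1} this proves \eqref{eq:comm}.
Adding $\|T(a,\Lambda^sf)\|_0\lesssim\|a\|_9\|f\|_{s+r}$ gives \eqref{eq:prod}.
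\end{proof}

In particular, a fixed smooth function or matrix $a$ satisfies
\begin{equation}\label{eq:coef}
\|af\|_s\lesssim\|f\|_s,\qquad\|[\Lambda^s,a]f\|_0\lesssim\|f\|_{s-1}\qquad\text{for }s\ge10,\ f\in X^s .
\end{equation}

\begin{lem}\label{lem:inv}
Let $a$ be $m$ or $G$, and let $Q$ be an orthogonal projection in $L^2$ which commutes with all $S_n$.
For $s=0$ and for $s\ge10$, the map $f\mapsto Q(af)$ is an isomorphism of $QX^s$, with bounds independent of $Q$.
\end{lem}

\begin{proof}
The case $s=0$ follows from positivity.
For $s\ge10$ and $f\in QX^s$,
\[
\|f\|_s^2\lesssim(a\Lambda^sf,\Lambda^sf)=(\Lambda^sQ(af),\Lambda^sf)-([\Lambda^s,a]f,\Lambda^sf).
\]
So $\|f\|_s\lesssim\|Q(af)\|_s+\|f\|_{s-1}$, and the last term is removed by \eqref{eq:interp} and the case $s=0$.
The same bound holds uniformly for $(1-t)I+ta$, $t\in[0,1]$, and the method of continuity gives surjectivity.
\end{proof}

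\subsection{The linearized system}
Let $R$ be the inverse of $w\mapsto\bP(Gw)$ on the range of $\bP$.
We write \eqref{eq:ball} as
\begin{equation}\label{eq:abstract}
\partial_tU=\cA U+\cN(U).
\end{equation}
If $\tau>0$, then $U=(\theta,w)$ lies in $\bX^s=X^s\times\bP(X^s)^d$, and
\begin{align*}
\cA U&=\bigl(w_d/m,\ -\tau^{-1}(w+R\bP(\theta e_d))\bigr),\\
\cN(U)&=-\bigl(v\cdot\nabla\theta,\ R\bP G(v\cdot\nabla w+\Gamma(w,w))\bigr).
\end{align*}
If $\tau=0$, then $U=\theta$ lies in $\bX^s=X^s$, and
\[
w=-R\bP(\theta e_d),\qquad\cA U=w_d/m,\qquad\cN(U)=-v\cdot\nabla\theta .
\]
We denote the norm of $\bX^s$ by $|\cdot|_s$.
For $s=0$ and $s\ge10$, Lemma~\ref{lem:inv} shows in both cases that $|U|_s\simeq\|\theta\|_s+\|w\|_s$ and that $\cA$ is a bounded operator on $\bX^s$.

Every function of $y_d$, with $w=0$, belongs to the kernel of $\cA$, so $e^{t\cA}$ does not decay.
The next result says that it does not grow at any level of regularity.

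\begin{prop}\label{prop:semigroup}
For every $s\ge10$ we have $|e^{t\cA}U|_s\lesssim|U|_s$, uniformly in $t\ge0$.
\end{prop}

\begin{proof}
We complexify the spaces and claim that
\begin{equation}\label{eq:resolvent}
|\lambda|\,|U|_s\lesssim|(\lambda-\cA)U|_s\qquad\text{for }\operatorname{Re}\lambda>0,\ U\in\bX^s .
\end{equation}
Since $\cA$ is bounded, this is clear for $|\lambda|\ge\lambda_0$ with a suitable constant $\lambda_0$.
Let $|\lambda|\le\lambda_0$ and put $H=(\lambda-\cA)U=(f,g)$, where $g$ is absent if $\tau=0$.
Then
\[
\lambda m\theta-w_d=mf,\qquad\bP\bigl[(1+\tau\lambda)Gw+\theta e_d\bigr]=\tau\bP(Gg).
\]
Apply $\Lambda^s$, test the equations with $\Lambda^s\theta$ and $\Lambda^sw$, and add the first identity to the complex conjugate of the second.
The projection drops out by Lemma~\ref{lem:scale}(c), and the coupling terms cancel.
With
\[
\alpha=(m\Lambda^s\theta,\Lambda^s\theta),\qquad\beta=(G\Lambda^sw,\Lambda^sw),\qquad z=\lambda\alpha+(1+\tau\bar\lambda)\beta,
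\]
we obtain from \eqref{eq:coef}
\[
|z|\lesssim|H|_s\bigl(\|\theta\|_s+\|w\|_s\bigr)+|\lambda|\,\|\theta\|_{s-1}\|\theta\|_s+\|w\|_{s-1}\|w\|_s .
\]
On the other hand, $\beta\le\operatorname{Re}z$ and $|\lambda|\alpha\le|z|+(1+\tau\lambda_0)\beta$.
Hence $N_s=|\lambda|^{1/2}\|\theta\|_s+\|w\|_s$ satisfies $N_s^2\lesssim|z|$, and therefore
\[
N_s\lesssim|\lambda|^{-1/2}|H|_s+N_{s-1}.
\]
For $s=0$ there are no commutators, so $N_0\lesssim|\lambda|^{-1/2}|H|_0$.
By \eqref{eq:interp} we have $N_{s-1}\le\eps N_s+C_\eps N_0$ with $C_\eps$ independent of $\lambda$.
Thus $N_s\lesssim|\lambda|^{-1/2}|H|_s$, which implies \eqref{eq:resolvent}.

By the method of continuity, the open right half-plane lies in the resolvent set of $\cA$, and $\lambda(\lambda-\cA)^{-1}$ is bounded there.
An operator with this property generates a bounded analytic semigroup, with a bound depending only on the resolvent bound; see \cite[Section~3.7]{ABHN}.
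\end{proof}

\section{Local well-posedness}\label{sec:local}

\subsection{Estimates of the nonlinear terms}
We use the energies
\[
\cE_s=(m\Lambda^s\theta,\Lambda^s\theta)+\tau(G\Lambda^sw,\Lambda^sw)\simeq|U|_s^2 .
\]

\begin{prop}\label{prop:nonlinear}
For $s\ge10$ and smooth $U$,
\begin{equation}\label{eq:N}
|\cN(U)|_s\lesssim|U|_{10}|U|_{s+1}.
\end{equation}
For $s\ge11$, every solution of \eqref{eq:ball} satisfies
\begin{equation}\label{eq:top}
\frac{\mathrm d}{\mathrm dt}\cE_s\lesssim\bigl(|U|_{s-1}+|U|_{10}|U|_s\bigr)|U|_s .
\end{equation}
\end{prop}

\begin{proof}
Since $v=w/J$ and $w=\bP w$, estimate \eqref{eq:N} follows from \eqref{eq:prod}, \eqref{eq:coef} and Lemma~\ref{lem:inv}.

Put $L=|U|_{s-1}+|U|_{10}|U|_s$.
The same three results and the equations give
\[
\|v\cdot\nabla\theta\|_{s-1}+\|v\cdot\nabla w\|_{s-1}+\|\Gamma(w,w)\|_s+\|\partial_t\theta\|_{s-1}+\tau\|\partial_tw\|_{s-1}\lesssim L .
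\]
Next, for $f=\theta$ or $f=w$,
\[
[\Lambda^s,v\cdot\nabla]f=[\Lambda^s,J^{-1}](w\cdot\nabla f)+J^{-1}[\Lambda^s,w\cdot\nabla]f ,
\]
and this is $O(L)$ in $L^2$ by Lemma~\ref{lem:comm}.
We apply $\Lambda^s$ to \eqref{eq:ball} and commute it with $m$ and $G$ by \eqref{eq:coef}.
For $\Theta=\Lambda^s\theta$ and $W=\Lambda^sw=\bP W$ this yields, with errors in $L^2$,
\[
m(\partial_t+v\cdot\nabla)\Theta-W_d=O(L),\qquad\bP\bigl[\tau G(\partial_t+v\cdot\nabla)W+GW+\Theta e_d\bigr]=O(L).
\]
Test these with $\Theta$ and $W$ and add.
The coupling terms cancel, and $(GW,W)\ge0$.
As $v$ is tangent to the sphere and $G$ is symmetric, an integration by parts bounds the transport terms by $C\|w\|_{C^1}|U|_s^2\lesssim L|U|_s$.
\end{proof}

\subsection{Construction of local solutions}

\begin{prop}\label{prop:local}
For smooth $U_0$, system \eqref{eq:ball} has a unique solution on a maximal interval $[0,T^*)$.
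If $T^*<\infty$, then $|U|_{10}$ is unbounded on it.
\end{prop}

\begin{proof}
Apply $S_N$ to both equations, and look for $\theta\in\cP_N$ and $w\in\bP\cP_N^d$ with initial value $S_NU_0$.
By Lemma~\ref{lem:inv} with $Q=S_N$ and $Q=S_N\bP$, this is an ordinary differential equation.
The proof of \eqref{eq:top} applies to it uniformly in $N$, because $S_N$ commutes with $\Lambda^s$ and fixes the test functions.
The case $s=11$ gives a bound on an interval whose length depends only on a bound for $|U_0|_{11}$.
On that interval, Gronwall's inequality bounds the approximations in every $X^s$, and the equations then bound their time derivatives.
A subsequence converges by the Arzel\`a--Ascoli theorem to a solution, which is smooth by Lemma~\ref{lem:scale}(a) and \eqref{eq:abstract}.

If $|U|_{10}$ is bounded on a finite interval, then so is $|U|_{11}$ by \eqref{eq:top}, and the solution can be continued.
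Finally, the difference $(\tilde\rho,\tilde u)$ of two solutions of \eqref{eq:model} satisfies, with norms in $L^2(\Omega)$,
\[
\frac{\mathrm d}{\mathrm dt}\bigl(\|\tilde\rho\|^2+\tau\|\tilde u\|^2\bigr)+2\|\tilde u\|^2\le C\bigl(\|\tilde\rho\|\,\|\tilde u\|+\tau\|\tilde u\|^2\bigr)
\]
on compact time intervals. This gives uniqueness.
\end{proof}

\section{Global well-posedness close to equilibria}\label{sec:global}

\subsection{The splitting and the decay estimate}
The force which drives the flow is
\[
q=\bP(\theta e_d),
\]
and it vanishes for functions of $y_d$.
It controls the mean value zero part in \eqref{eq:split}, with a loss of derivatives.
That part controls the average, because we have subtracted the profile $\rho_0^*$.

\begin{lem}\label{lem:split}
There is $\delta_0\in(0,1]$, depending only on a lower bound for $\sigma$, such that at every time at which a solution satisfies $\|\theta\|_{10}\le\delta_0$,
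\[
\|\theta_\avg\|_0\lesssim\|\theta_\osc\|_0\lesssim\|q\|_3 .
\]
\end{lem}

\begin{proof}
Since $q-\theta e_d$ is a gradient, $\partial_i\theta=\partial_iq_d-\partial_dq_i$ for $i<d$.
The slices of $\B$ are balls of radius at most one.
Poincar\'e's inequality on each slice and Lemma~\ref{lem:scale}(a) give
\[
\|\theta_\osc\|_0\lesssim\|\nabla'\theta\|_0\lesssim\|q\|_{H^1}\lesssim\|q\|_3 .
\]
By Lemma~\ref{lem:scale}(c) and \eqref{eq:C1}, we have $\|\theta_\avg\|_{C^1}\lesssim\|\theta\|_{10}$.
So for small $\delta_0$ the profile $g=\rho_0^*+\theta_\avg$ is decreasing, that is, $g^*=g$.
Rearrangement is a contraction in $L^2(\Omega)$, by the Hardy--Littlewood inequality $\int fg\le\int f^*g^*$.
As $\rho^*=\rho_0^*$ and $\Phi$ preserves the height,
\[
\|\theta_\avg\|_{L^2(\Omega)}=\|\rho^*-g^*\|_{L^2(\Omega)}\le\|\rho-g\|_{L^2(\Omega)}=\|\theta_\osc\circ\Phi^{-1}\|_{L^2(\Omega)} .\qedhere
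\]
\end{proof}

In the next two propositions the constants are independent of $T$.

\begin{prop}\label{prop:decay}
Let $s\ge20$, and let a solution on $[0,T]$ satisfy $|U|_{10}\le\delta_0$ and $|U|_s\le M$.
Then
\[
|U(t)|_{s/2}\lesssim M(1+t)^{-(s-3)/12},\qquad t\in[0,T].
\]
\end{prop}

\begin{proof}
By \eqref{eq:energy} and \eqref{eq:potential}, the quantity $E=\int_\B Jy_d\theta\rd y+\frac\tau2(Gw,w)$ satisfies
\[
E\simeq|U|_0^2,\qquad E'=-(Gw,w).
\]
Since $\theta$ and $w$ are bounded in $C^1$, we have $\|\partial_t\theta\|_0+\|v\cdot\nabla w+\Gamma(w,w)\|_0\lesssim\|w\|_0$.
Testing the second equation of \eqref{eq:ball} with $q$, and using $\|\partial_tq\|_0\le\|\partial_t\theta\|_0$, we find
\[
\tau\frac{\mathrm d}{\mathrm dt}(Gw,q)+\frac12\|q\|_0^2\lesssim\|w\|_0^2 .
\]
For a small constant $\kappa>0$, the functional $E_1=E+\kappa\tau(Gw,q)$ therefore satisfies
\[
E_1\simeq|U|_0^2,\qquad E_1'\le-cD^2,\qquad\text{where }D=\|w\|_0+\|q\|_0 .
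\]
We have $\|q\|_s\le\|\theta\|_s$, so Lemma~\ref{lem:split} and \eqref{eq:interp} give
\[
|U|_0\lesssim\|q\|_3+\|w\|_3\lesssim D^{1-3/s}M^{3/s}.
\]
Hence $e=E_1/M^2$ obeys $e'\le-c\,e^{s/(s-3)}$ and $e(0)\lesssim1$.
It follows that $|U(t)|_0\lesssim M(1+t)^{-(s-3)/6}$, and a further use of \eqref{eq:interp} completes the proof.
\end{proof}

\subsection{Uniform bounds}
The linear evolution does not damp the averages.
As in \cite{BBHR}, the forcing must then be measured in $L^1$ with respect to time.

\begin{prop}\label{prop:bounded}
Let a solution satisfy
\begin{equation}\label{eq:boot}
|U(t)|_{10}\le\delta_0(1+t)^{-3},\qquad t\in[0,T].
\end{equation}
Then $|U(t)|_s\lesssim|U_0|_{s+1}$ on $[0,T]$ for every $s\ge10$.
\end{prop}

\begin{proof}
Let $M(t)=\sup_{[0,t]}|U|_s$.
Since $|U|_{10}$ is integrable, \eqref{eq:top} with $s+1$ in place of $s$ gives
\[
|U(t)|_{s+1}\lesssim|U_0|_{s+1}+tM(t).
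\]
By Duhamel's formula for \eqref{eq:abstract}, Proposition~\ref{prop:semigroup} and \eqref{eq:N},
\[
M(t)\lesssim|U_0|_s+\int_0^t(1+r)^{-3}|U(r)|_{s+1}\rd r\lesssim|U_0|_{s+1}+\int_0^t(1+r)^{-2}M(r)\rd r .
\]
The assertion follows from Gronwall's inequality.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:stable}}

\begin{proof}[Proof of Theorem~\ref{thm:ball}]
Suppose that \eqref{eq:boot} holds for some $T<T^*$.
Propositions~\ref{prop:bounded} and \ref{prop:decay} with $s=40$ give
\[
|U(t)|_{10}\le C_*|U_0|_{41}(1+t)^{-3},\qquad t\in[0,T].
\]
The constants $C_*\ge1$ and $\delta_0$ can be fixed on a $C^\infty$-neighbourhood of $(\rs,0)$.
By Proposition~\ref{prop:rearr}, $U_0\to0$ in $C^\infty$ as the data tend to $(\rs,0)$.
We may thus shrink the neighbourhood so that $C_*|U_0|_{41}\le\delta_0/2$ on it.
By continuity, \eqref{eq:boot} then holds for all $T<T^*$, and $T^*=\infty$ by Proposition~\ref{prop:local}.

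The two propositions now apply for every $s\ge20$ without further smallness assumptions.
They give $|U(t)|_{s/2}\lesssim|U_0|_{s+1}(1+t)^{-(s-3)/12}$, and Lemma~\ref{lem:scale}(a) turns this into the asserted estimate.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stable}]
Every $C^\infty$-neighbourhood of $(\rs,0)$ contains all data in some $C^k$-ball.
Transforming back with $\Phi$, we obtain existence, uniqueness and \eqref{eq:decay} from Theorem~\ref{thm:ball}.
The statements on $\rho_0^*$ are in Proposition~\ref{prop:rearr}.
For fixed $n$, the constant in Theorem~\ref{thm:ball} stays bounded as the data tend to $(\rs,0)$, while $(\theta_0,w_0)\to0$ in $C^\infty$. Hence $K_n\to0$.
\end{proof}

\section{Proof of the instability}\label{sec:inst}

We now prove Theorem~\ref{thm:unstable}.
Call a critical point $p$ a \emph{pit} if, near $p$, the domain is $\{x_d>\varphi(x')\}$ with $\nabla^2\varphi(p')$ positive definite.
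A \emph{peak} is a pit of the reflected domain.
The reflection $(x_d,u_d,\rho)\mapsto(-x_d,-u_d,-\rho)$ preserves \eqref{eq:model} and the class of profiles $\rs$.
It therefore suffices to treat domains without a pit, and domains with both a pit and a peak.

Let $\eps_0<\min|\rs'|$.
In each case we choose data $\rho_0$ depending on a small $\eps>0$, with $\rho_0\to\rs$ in $C^\infty$ as $\eps\to0$, and we suppose that a global solution satisfies \eqref{eq:close}.
Let $t_n$ and $\rho_\infty$ be as in Lemma~\ref{lem:energy}.
Then $\nabla\rho_\infty$ is everywhere a negative multiple of $e_d$.

\subsection{Domains without a pit}
Let $p$ be a lowest point of $\oO$, and put
\[
\rho_0(x)=\rs\bigl(x_d+\eps|x'-p'|^2\bigr).
\]
Its maximum is $M=\rs(-1)$. By equimeasurability,
\begin{equation}\label{eq:cap}
|\{\rho_\infty\ge M-r\}|=|\{\rho_0\ge M-r\}|\le C_\eps\,r^{(d+1)/2},\qquad r>0 .
\end{equation}
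Let $\rho_\infty$ attain its maximum $M$ at a point which we take as the origin.
By the direction of $\nabla\rho_\infty$, this is a boundary point with outer normal $-e_d$.
Near it, $\Omega=\{x_d>\varphi(x')\}$ with $\varphi(0)=0$ and $\nabla\varphi(0)=0$.
It is not a pit, so after a horizontal rotation $e_1$ is an eigenvector of $\nabla^2\varphi(0)$ with eigenvalue at most zero.
Hence there is $C_0>0$ such that for every $\kappa>0$, in some neighbourhood of the origin,
\[
\varphi(x')\le Q_\kappa(x'):=\kappa x_1^2+C_0\sum_{1<i<d}x_i^2 .
\]
For small $r$, the cylinder $\{Q_\kappa<r\}\times(r,2r)$ lies in $\Omega$, and its volume is $c\,\kappa^{-1/2}r^{(d+1)/2}$.
On it, $\rho_\infty(x)=\rho_\infty(0,x_d)\ge M-2r\|\nabla\rho_\infty\|_\infty$.
For small $\kappa$ this contradicts \eqref{eq:cap}.

\subsection{Domains with a pit and a peak}
The idea is to fill a pit up to the next critical point, and to perturb the density so that the fluid belonging there has too little volume.

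\emph{Step 1: the basin.}
Let $p_0$ be a pit, at height $z_0$.
For $z>z_0$, let $W_z$ be the component of $\oO\cap\{x_d<z\}$ containing $p_0$.
Let $z_1\in(z_0,1]$ be the supremum of all $z$ for which $W_z$ contains no critical point except $p_0$.
Then $W=W_{z_1}=\bigcup_{z<z_1}W_z$ contains no other critical point either.
By Ehresmann's theorem on $W\setminus\{p_0\}$, all horizontal slices of $W$ are connected, since those near $p_0$ are.
Let
\[
K=\overline W\setminus W\subset\{x_d=z_1\}.
\]

The set $K$ contains a point $a\in\Omega$.
Otherwise $W\cap\Omega$ is open and closed in $\Omega$, so that $z_1=1$ and $W=\oO\cap\{x_d<1\}$.
Then the peak is a highest point, and it is the only one because the slices just below it are connected.
This would give \eqref{H}.

The set $K$ also contains a critical point $p_1$.
Otherwise every point of the compact set $K$ has a product neighbourhood in $\oO$, with $x_d$ as one coordinate, whose lower half lies in $W$.
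For $z$ slightly larger than $z_1$, the set $W_z$ then lies in the union of $W$ and finitely many of these neighbourhoods.
This contradicts the definition of $z_1$.

\emph{Step 2: the data.}
Take an open ball $B$ centred at $a$ with $\overline B\subset\Omega$, and $\chi\in C_c^\infty(B)$ with $\chi\ge0$ and $\chi(a)>0$.
Put
\[
\rho_0=\rs-\eps\chi,\qquad c=\rs(z_1).
\]
Let $A$ be the component of $\{x\in\oO:\rho_0(x)>c\}$ containing $p_0$.
It lies in $W$ and misses a neighbourhood of $a$, so $|A|<|W|$.
The set $W\setminus B$ is connected, because a path in $W$ can be diverted along the lower half of $\partial B$.
Its closure $Y$ is connected and contains $p_0$ and $p_1$, and $\rho_0\ge c$ on $Y$.

\emph{Step 3: the critical points.}
The points $p_0$ and $p_1$ are critical for $\rho_0|_{\partial\Omega}$, so $X_t(p_i)$ is critical for $\rho(t)|_{\partial\Omega}$.
Since $\rho(t_n)\to\rho_\infty$ in $C^1$, every limit point of $X_{t_n}(p_i)$ is a critical point of the height, at which $\rho_\infty=\rho_0(p_i)$.

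Fix a compact neighbourhood of $p_0$ in $\partial\Omega$ containing no other critical point.
If $\eps_0$ is small, depending only on $\Omega$ and $\rs$, then by \eqref{eq:close} the function $\rho(t)|_{\partial\Omega}$ has no critical point on the boundary of this neighbourhood.
So $X_t(p_0)$ never leaves it, and
\begin{equation}\label{eq:pit}
X_{t_n}(p_0)\to p_0,\qquad\rho_\infty(p_0)=\rs(z_0)>c .
\end{equation}

\emph{Step 4: the contradiction.}
Since the slices of $W$ are connected, $\rho_\infty=f(x_d)$ on $W$ with $f$ strictly decreasing.
Choose $z<z_1$ with $|W_z|>|A|$.
Suppose that $f(z)>c$.
For large $n$, the connected set $W_z$ then lies in $\{\rho(t_n)>c\}$ and contains $X_{t_n}(p_0)$.
Hence $W_z\subset X_{t_n}(A)$, which is impossible because the flow preserves volume.

Thus $f(z)\le c$, and $f(z')<c$ for a fixed $z'\in(z,z_1)$.
For large $n$ we have $\rho(t_n)<c$ on the boundary of $W_{z'}$ relative to $\oO$.
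The connected set $X_{t_n}(Y)$ meets $W_{z'}$ by \eqref{eq:pit}, and $\rho(t_n)\ge c$ on it, so it is contained in $W_{z'}$.
A limit point of $X_{t_n}(p_1)$ is therefore a critical point in $\overline{W_{z'}}\subset W$ at which $\rho_\infty=c$.
But the only critical point in $W$ is $p_0$, where $\rho_\infty>c$.
This contradiction proves Theorem~\ref{thm:unstable}. \qed

\end{document}
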